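\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\Lap}{\Delta}
\newcommand{\rin}{r_{\mathrm{in}}}
\newcommand{\rout}{r_{\mathrm{out}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\res}{\llcorner}

\begin{document}

\title[Mean convex neighborhoods for the Allen--Cahn flow]{On mean convex neighborhoods and the inscribed radius under the Allen--Cahn flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Ilmanen's mean convex neighborhood conjecture for the parabolic Allen--Cahn equation, in all dimensions and without any monotonicity assumption on the solution. Near a cylindrical singularity of the limiting mean curvature flow, the diffuse interface moves strictly in one direction and is noncollapsed, uniformly in its width $\eps$. This includes the regions of size $\eps$ where its topology changes. Brendle's sharp estimate for the inscribed radius holds there whenever the speed is small compared to $1/\eps$. The main step is that every ancient solution asymptotic to a round cylinder is strictly monotone in time.
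\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, and let $u:\R^{n+1}\times I\to[-1,1]$ solve the Allen--Cahn equation
\begin{equation}\label{ac}
\D_t u=\Lap u+\eps^{-2}(u-u^3).
\end{equation}
As $\eps\to0$, the interface between the phases $u\approx 1$ and $u\approx -1$ converges weakly to a mean curvature flow \cite{ESS92,Ilm93,Ton03}. Where this flow is smooth and has multiplicity one, Nguyen--Wang \cite{NW20} showed that the nodal sets converge in $C^2$. These results do not describe the geometry of the interface near singularities.

For mean curvature flow itself, the picture near a cylindrical singularity is by now very precise. Andrews \cite{And12} proved that mean convex flows are noncollapsed. Brendle \cite{Bre15} found the sharp constants at points of high curvature, and Haslhofer--Kleiner \cite{HK15} recovered them by a blowup argument. Ilmanen conjectured that every cylindrical singularity has a mean convex neighborhood. This was proved for necks in \cite{CHH22,CHHW22}, and in general by Bamler--Lai \cite{BL25}. For ancient flows, these works give the following.

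\begin{theorem}[{Bamler--Lai \cite{BL25}, Haslhofer--Kleiner \cite[Cor. 1.5]{HK15}, \cite{HK17}}]\label{known}
Consider an ancient unit-regular integral Brakke flow in $\R^{n+1}$ of finite entropy. Suppose that a tangent flow at $-\infty$ is a round cylinder of multiplicity one. Then the flow consists of the boundaries of convex sets $K_t$. It is smooth with $H>0$ until it becomes extinct, if it ever does, and its inscribed radius is everywhere at least $1/H$. The tangent flows at points of extinction are round cylinders of multiplicity one.
\end{theorem}

Here and below, spheres count as cylinders; for them the statement follows from \cite{Hui84,Hui90}.

The purpose of this note is to establish the corresponding picture for \eqref{ac}. We know of no analogue of Andrews' maximum principle for this equation. Moreover, the topology of the interface changes at the scale $\eps$, where \eqref{ac} is not close to mean curvature flow.

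To state the results, let
\[
\mu_t=\frac{3}{2\sqrt2}\Big(\frac{\eps}{2}|\nabla u|^2+\frac{(1-u^2)^2}{4\eps}\Big)\,dx
\]
be the normalized energy measure. For $X=(x,t)$ put
\[
\Theta(X,r)=\int (4\pi r^2)^{-n/2}e^{-|y-x|^2/4r^2}\,d\mu_{t-r^2}(y).
\]
The \emph{entropy} of $u$ is the supremum of $\Theta$. We take all solutions to be defined for all large times. We call $u$ \emph{admissible} if its entropy is finite and it satisfies Modica's inequality $2\eps^2|\nabla u|^2\leq(1-u^2)^2$. Both conditions are preserved by the flow \cite{Ilm93}. They hold, with a uniform entropy bound, for the usual initial data
\begin{equation}\label{data}
u_\eps(\cdot,0)=g(d/\eps),\qquad g(z)=\tanh(z/\sqrt2),
\end{equation}
where $d$ is the signed distance to a smooth closed embedded hypersurface $M_0$, positive inside.

The rescaling $u^{X,r}(y,s)=u(x+ry,t+r^2s)$ solves \eqref{ac} with parameter $\eps/r$. A \emph{positive cylinder} is a round cylinder shrinking to its axis through the origin at time $0$, with the phase $+1$ inside and $-1$ outside. Fix a metric for convergence on $\R^{n+1}\times(-\infty,0)$ in the following sense: the measures $\mu_s\,ds$ converge weakly, and the functions converge in $L^1_{\mathrm{loc}}$. (Both are extended by zero where they are not defined.) We say that $u$ is \emph{$\eta$-cylindrical at $(X,r)$} if $\eps\leq\eta r$, if $u$ is defined from time $t-r^2/\eta$ on, and if $u^{X,r}$ is within distance $\eta$ of a positive cylinder.

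At a point where $u=0$ and $\nabla u\neq0$, write $V=|\D_tu|/|\nabla u|$ for the speed of the nodal set and $H$ for its mean curvature. Let $\rin$ and $\rout$ be the radii of the largest open balls tangent at this point that lie in $\{u(\cdot,t)>0\}$ and in $\{u(\cdot,t)<0\}$, respectively.

\begin{theorem}\label{main}
For every $\Lambda<\infty$ there is an $\al=\al(n,\Lambda)>0$, and for all $\delta>0$ and $\beta\in(0,1)$ there is an $\eta=\eta(n,\Lambda,\delta,\beta)>0$, such that the following holds. Let $u$ be admissible with entropy at most $\Lambda$, and suppose that $u$ is $\eta$-cylindrical at $(X,r)$.
\begin{enumerate}[(a)]
\item If $|u(X)|\leq\beta$, then $\D_tu(X)<0$.
\item If $u(X)=0$ and $\nabla u(X)\neq0$, then at $X$ we have
\[
V\geq\frac1{\delta r}\qquad\text{and}\qquad\min\{\rin,\rout\}\geq\frac{\al}{V}.
\]
\item If in addition $V\leq\eta/\eps$, then $|H-V|\leq\delta V$, and
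\[
\rin\geq\frac{1}{(1+\delta)V}\qquad\text{and}\qquad\rout\geq\frac1{\delta V}.
\]
\end{enumerate}
\end{theorem}

Suppose that admissible solutions with bounded entropy and $\eps\to0$ converge to a Brakke flow that has a cylindrical tangent flow of multiplicity one at $X_0$. After replacing $u$ by $-u$ if necessary, the hypothesis of Theorem \ref{main} holds for all small $\eps$ and all $X$ in a fixed spacetime neighborhood of $X_0$. Thus (a) is the mean convex neighborhood property for \eqref{ac}. In that neighborhood the nodal set is a smooth hypersurface of spacetime, and it never moves backwards. Part (b) is Andrews' condition and part (c) is Brendle's estimate, with the speed in place of the mean curvature. The constant $1$ in (c) is optimal, because of the cylinder $S^1\times\R^{n-1}$.

At the scale $\eps$, the theorem rests on a rigidity statement for entire solutions.

\begin{theorem}\label{ancient}
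Let $v$ be an ancient admissible solution of \eqref{ac} with $\eps=1$. Suppose that $v^{0,R_j}$ converges to a positive cylinder for some sequence $R_j\to\infty$. Then $\D_tv<0$ everywhere.
\end{theorem}

Radial ancient solutions are constructed in \cite{dPG18}, and traveling waves with paraboloid-like interfaces in \cite{CGHNR07}. For traveling waves with a cylindrical blowdown, Theorem \ref{ancient} shows that monotonicity in the direction of propagation is automatic.

For a global statement, say that $M_0$ \emph{develops only cylindrical singularities} if the following holds. Its level set flow $M_t$ does not fatten, and $\HH^n\res M_t$ is a Brakke flow. Moreover, each point of this flow is either a smooth point separating the inside from the outside, or has a round cylinder of multiplicity one as a tangent flow. This is the case for mean convex hypersurfaces in every dimension \cite{Whi00,Whi03,HK17}, and for generic surfaces in $\R^3$ \cite{CCMS24,CCS23,BK23,CHH22,HW20}.

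\begin{corollary}\label{global}
Suppose that $M_0$ develops only cylindrical singularities, and let $u_\eps$ have the initial data \eqref{data}. For every $\eta>0$, each singular point has a neighborhood at every point of which $u_\eps$ or $-u_\eps$ is $\eta$-cylindrical at a fixed scale $r\leq1$, for all small $\eps$. For positive times, the nodal sets converge locally in $C^2$ away from the singular set.

If $M_0$ is strictly mean convex, then for all $t_0,\delta>0$ there is a $C<\infty$ such that the following holds on $\{u_\eps=0\}\cap\{t\geq t_0\}$ for all small $\eps$. We have $\D_tu_\eps<0$, and $\min\{\rin,\rout\}\geq 1/(CV)$ wherever $\nabla u_\eps\neq0$. The estimates in Theorem \ref{main}(c) hold whenever
\[
C\leq V\leq\frac1{C\eps}.
\]
Furthermore, the arrival times of the nodal sets converge to the arrival time of $M_t$ in $C^1_{\mathrm{loc}}$ inside $M_0$.
\end{corollary}

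These results have clear limits. We use Theorem \ref{known} as a black box, and we make no progress on the multiplicity one or genericity conjectures for mean curvature flow. We do not classify the solutions in Theorem \ref{ancient}, and we do not determine the best noncollapsing constant when $V$ is comparable to $1/\eps$.

The proof follows the scheme of \cite{HK15,Whi03}: pass to a limit, and then apply the strong maximum principle. At scales much larger than $\eps$, we identify the limits by selecting a largest bad scale, as in \cite{CHH22,BL25}. This determines the sign of $\D_tu$ on the part of the interface that is nearly flat at the scale $\eps$. To carry the sign into the remaining part, we slide the solution in time, in the spirit of the sliding method of \cite{BN91,BHM00}.

\section{The proof}

\subsection*{Preliminaries}
We use the following facts about admissible solutions with entropy at most $\Lambda$. We may assume $\Lambda\geq2$.

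\smallskip
(M) \emph{Monotonicity} \cite{Ilm93}. The function $r\mapsto\Theta(X,r)$ is nondecreasing.

\smallskip
(C) \emph{Compactness} \cite{Ilm93,Ton03}. If $\eps_j\to0$, then after passing to a subsequence the energy measures converge at every time to an integral Brakke flow $\{\mu_t\}$. Moreover $u_j(\cdot,t)\to\chi_t$ in $L^1_{\mathrm{loc}}$, where $\chi_t=\pm1$ and $|\nabla\chi_t|\leq2\mu_t$. Off the spacetime support of the flow, $|u_j|\to1$ locally uniformly. Hence $\chi$ is constant on each component of the complement of the support.

\smallskip
(R) \emph{Regularity} \cite{NW20}. If the limit flow has Gaussian density one at a point, then it is smooth and of multiplicity one in a spacetime neighborhood of that point. In this neighborhood the nodal sets of $u_j$ are graphs separating the two phases, with $\nabla u_j\neq0$ on them. They converge to the flow in the parabolic $C^2$ topology, so their normal velocities converge too. In particular, the limit flow is unit-regular.

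\smallskip
(G) \emph{Gap theorem} \cite{NW20}. An eternal solution with $\eps=1$ and entropy at most $1$ is either a constant $\pm1$, or a static profile $g(x\cdot e+z_0)$ with $|e|=1$.

\smallskip
When $\eps=1$, all derivatives of a solution are bounded by universal constants one unit of time after the initial time. So sequences of such solutions subconverge smoothly.

The Gaussian densities of round cylinders lie between $\sqrt2$ and $8/5$ \cite{Sto94}. We define
\[
\rho(X)=\inf\{r>0:\Theta(X,r)\geq 6/5\}.
\]
The energy density is at most $C/\eps$, so $\Theta(X,r)\leq Cr/\eps$, and therefore $\rho\geq\eps/C$.

A sequence $u_j$ of admissible solutions with entropy at most $\Lambda$ will be called \emph{cylindrical} if $u_j$ is $\eta_j$-cylindrical at $(0,1)$ for some $\eta_j\to0$. Passing to a subsequence, we always assume that it converges to a positive cylinder for $t<0$. Then $\rho_j:=\rho_{u_j}(0)$ tends to zero, and $\Theta_{u_j}(0,\rho_j)=6/5$.

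A \emph{model} is one of the following flows with phases:
\begin{itemize}
\item a flow $\D K_t$ as in Theorem \ref{known}, with the phase $+1$ in $K_t$ and $-1$ outside;
\item a static hyperplane separating the two phases;
\item the empty flow, with a constant phase.
\end{itemize}

\subsection*{Limits at scales larger than $\eps$}
Consider pairs $(\mu,\chi)$, where $\mu$ is a measure on $\R^{n+1}$ of entropy at most $\Lambda$, and $\chi:\R^{n+1}\to[-1,1]$. Fix a metric on these pairs that induces weak convergence of $\mu$ and $L^1_{\mathrm{loc}}$ convergence of $\chi$. Let $\KK$ be the set of pairs $(\HH^n\res\D K,\,2\cdot1_K-1)$, where $K$ is closed and convex, $K$ is empty or has interior points, and $\D K$ has entropy at most $8/5$. Every time slice of a model belongs to $\KK$.

\begin{lemma}\label{isolation}
There is a $\gamma=\gamma(n,\Lambda)>0$ with the following property. Let $\mu$ be the weight of an integral varifold shrinker of entropy at most $\Lambda$, and let $\chi=\pm1$ satisfy $|\nabla\chi|\leq2\mu$. If $(\mu,\chi)$ has distance at most $\gamma$ from $\KK$, then it belongs to $\KK$, and the corresponding set $K$ is a solid round cylinder, a halfspace, $\R^{n+1}$, or empty.
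\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\mu_i,\chi_i)$ whose distances from elements of $\KK$, given by convex sets $K_i$, tend to zero. We may assume that $(\mu_i,\chi_i)\to(\mu,\chi)$, where $\mu$ is again a shrinker, and that $K_i\to K$ in the local Hausdorff sense.

If $K$ has interior points, then $\mu=\HH^n\res\D K$. If not, then $\mu=2\HH^n\res K$, and this must vanish because the entropy of $\mu$ is at most $8/5$. In either case $(\mu,\chi)\in\KK$. Every tangent cone of $\mu$ is a stationary boundary of a convex cone, hence a hyperplane. By Allard's theorem $\mu$ is smooth. By the classification of embedded mean convex shrinkers \cite{Hui90,CM12}, it is a round cylinder, a hyperplane, or zero.

We claim that $\mu_i$ is of the same type for large $i$. The Gaussian areas converge, and a nonzero shrinker has Gaussian area at least $1$. This settles the case $\mu=0$. The case of a hyperplane follows from Allard's theorem and the local regularity theorem \cite{Whi05}. If $\mu$ is a cylinder, the convergence is smooth on compact sets. We can then apply the rigidity theorem of Colding--Ilmanen--Minicozzi \cite[Thm. 0.1]{CIM15}: a shrinker of bounded entropy that is smooth and embedded, with $H\geq0$ and $|A|$ bounded, in a sufficiently large ball is a generalized cylinder. This proves the claim.

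Finally, $\chi_i$ is constant on each component of the complement of the support of $\mu_i$, and it is close to $\chi$ in $L^1_{\mathrm{loc}}$. Hence $(\mu_i,\chi_i)$ satisfies the conclusion for large $i$, a contradiction.
\end{proof}

\begin{proposition}\label{models}
Let $u_j$ be a cylindrical sequence.
\begin{enumerate}[(i)]
\item If $r_j\to0$ and $\eps_j/r_j\to0$, then every limit of $u_j^{0,r_j}$ is a model.
\item Let $v$ be a smooth limit of $u_j^{0,\eps_j}$, and suppose that $\Theta_v(Y,r)\geq6/5$ for some $Y$ and $r$. Then every blowdown of $v$ is a positive cylinder.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_j(r)$ be the distance from $\KK$ to the pair consisting of the energy measure and the values of $u_j^{0,r}$ at time $-1$. This is a continuous function of $r$. We first prove (i) under the extra assumption
\begin{equation}\label{close}
d_j(r)\leq\gamma\qquad\text{for all }r\in[r_j,1].
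\end{equation}
By (C) and (R), a limit is an ancient unit-regular integral Brakke flow. For each $L\geq1$, its slice at time $-L^2$, rescaled by $1/L$, has distance at most $\gamma$ from $\KK$. Take a tangent flow at $-\infty$, and use $BV$ compactness to pass the phases to the limit. Lemma \ref{isolation} applies to its slice at time $-1$.

If this slice is a solid cylinder, then the flow is of the form $\D K_t$ as in Theorem \ref{known}. The complement of its support has two components, and the phases on them are determined by the tangent flow at $-\infty$. If the slice is a halfspace, then the flow has entropy one. By monotonicity and unit-regularity it is a static hyperplane. In the remaining cases the flow is empty. So the limit is a model.

Next we show that \eqref{close} holds for all large $j$. If not, then along a subsequence there is a largest $s_j\in[r_j,1]$ with $d_j(s_j)\geq\gamma$. Since $u_j$ converges to a positive cylinder, we have $s_j\to0$. The previous argument applies to the scales $s_j$, so $u_j^{0,s_j}$ subconverges to a model. But then $d_j(s_j)\to0$ along this subsequence, which is absurd. This proves (i).

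By a diagonal argument, every blowdown of the solution $v$ in (ii) is a limit of the kind considered in (i). It is therefore a model. By (M) it is selfsimilar for $t<0$, with density at least $6/5$. Hence it is a positive cylinder.
\end{proof}

\subsection*{The nearly flat part of the interface}
To find the sign of $\D_tu$ across the whole transition layer, we need a simple Liouville theorem. We write $|Y|$ for the Euclidean norm on spacetime.

\begin{lemma}\label{liouville}
There is a $\kappa=\kappa(n)>0$ with the following property. Let $w$ be a constant $\pm1$ or a static profile. Suppose that $Q$ solves
\[
\D_tQ=\Lap Q+(1-3w^2)Q\qquad\text{on }\R^{n+1}\times(-\infty,0],
\]
that $|Q(Y)|\leq Ce^{\kappa|Y|}$, and that $Q=0$ on $\{w=0\}$. Then $Q\equiv0$.
\end{lemma}

\begin{proof}
Suppose that $w=g(z)$, where $z=x\cdot e+z_0$. By symmetry it suffices to work in $\{z\geq0\}$. For $\psi=g+g'-\sigma e^{-z}$ we compute
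\[
-\psi''-(1-3g^2)\psi=2g^3+\sigma(2-3g^2)e^{-z}.
\]
Fix $\sigma>0$ so small that both this expression and $\psi$ are bounded below by a positive constant. Note also that $\psi$ and $\psi'$ are bounded. For small $\kappa$, the function
\[
B=\psi(z)\exp\big(2\kappa\sqrt{1+|x|^2}-2\kappa t\big)
\]
is therefore a positive strict supersolution. The ratio $Q/B$ vanishes on $\{z=0\}$ and tends to zero at infinity. By the maximum principle it has no positive maximum and no negative minimum, so $Q=0$. If $w=\pm1$, use $\psi=1$ on all of $\R^{n+1}$.
\end{proof}

\begin{proposition}\label{slow}
Let $u_j$ be a cylindrical sequence with $|u_j(0)|\leq\beta<1$ and $\eps_j/\rho_j\to0$. Then $\D_tu_j(0)<0$ for large $j$. If moreover $u_j(0)=0$, then $\nabla u_j(0)\neq0$ for large $j$, and at the origin
\begin{equation}\label{slowest}
V\to\infty,\qquad \frac HV\to1,\qquad\liminf_{j\to\infty}V\rin\geq1,\qquad V\rout\to\infty.
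\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove each assertion along a subsequence. By Proposition \ref{models}, we may assume that $u_j^{0,\rho_j}$ converges to a model with $\Theta(0,1)=6/5$. So the model is a flow $\D K_t$ as in Theorem \ref{known}. The origin lies in its support by (C). It is a regular point, since the density at a point of extinction exceeds $6/5$. Let $H_0>0$ be the mean curvature there.

Suppose that $u_j(0)=0$. By (R), both $\rho_jV$ and $\rho_jH$ tend to $H_0$. The principal curvatures of $\D K_0$ at the origin lie in $[0,H_0]$. Consider an interior tangent ball of radius less than $1/H_0$, or an exterior tangent ball of any radius. By Theorem \ref{known}, its closure meets $\D K_0$ only at the origin, and it separates from $\D K_0$ strictly to second order. Near the origin the rescaled nodal sets converge in $C^2$, and away from $\D K_0$ the rescaled solutions converge locally uniformly to $\pm1$. Hence, for large $j$, the ball of the same radius tangent to the rescaled nodal set lies on the appropriate side of it. This proves \eqref{slowest}.

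For the first assertion, put $v_j=u_j^{0,\eps_j}$, $q_j=\D_tv_j$ and $\ell_j=\rho_j/\eps_j\to\infty$. Then
\[
\D_tq_j=\Lap q_j+(1-3v_j^2)q_j,\qquad |q_j|\leq C.
\]
The set $P_j=\{|Y|\leq\sqrt{\ell_j},\ t\leq0\}$ shrinks to the origin after parabolic rescaling by $1/\ell_j$. This has two consequences. First, by (M), any limit of translates of $v_j$ by points of $P_j$ has entropy at most one. By (G) it is a constant $\pm1$ or a static profile. Second, by (R),
\begin{equation}\label{nodal}
\ell_jq_j=-(H_0+o(1))|\nabla v_j|\qquad\text{uniformly on }P_j\cap\{v_j=0\}.
\end{equation}

Let $m_j$ be the maximum of $|q_j(Y)|e^{-\kappa|Y|}$ over $P_j$, and let it be attained at $Y_j$. We claim that $\ell_jm_j$ is bounded. Suppose that $\ell_jm_j\to\infty$. Since $q_j$ is bounded, we have $|Y_j|\leq C\log\ell_j$. The functions
\[
Q_j(Y)=q_j(Y_j+Y)/|q_j(Y_j)|
\]
satisfy $|Q_j(Y)|\leq e^{\kappa|Y|}$ for $t\leq0$ and $|Y|\leq\frac12\sqrt{\ell_j}$. By \eqref{nodal}, they tend to zero on the nodal sets. A subsequence therefore converges smoothly to a function $Q$ as in Lemma \ref{liouville}, with $|Q(0)|=1$. This is a contradiction, and the claim follows.

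Since $|v_j(0)|\leq\beta$, we may assume that $v_j\to g(z)$, where $z=x\cdot e+z_0$. By the claim, $\ell_jq_j$ subconverges smoothly on $\{t\leq0\}$ to a solution $Q$ of the linearized equation with $|Q|\leq Ce^{\kappa|Y|}$. The function $Q+H_0g'(z)$ solves the same equation, and it vanishes on $\{z=0\}$ by \eqref{nodal}. By Lemma \ref{liouville} it vanishes identically. Thus $\ell_jq_j(0)\to-H_0g'(z_0)<0$.
\end{proof}

\subsection*{Ancient solutions}

\begin{proof}[Proof of Theorem \ref{ancient}]
Let $X_j$ be any sequence of spacetime points and $r_j$ any sequence of scales. We can choose $R_j$ from the given blowdown sequence so large that $v^{X_j,R_j}$ is a cylindrical sequence and $r_j/R_j\to0$. Hence Propositions \ref{models} and \ref{slow} apply to limits of $v$ with arbitrary centers and scales. In particular, there is a $\rho_0<\infty$ such that
\begin{equation}\label{flatpart}
|v(Y)|\leq\tfrac34\ \text{ and }\ \rho(Y)>\rho_0\quad\Longrightarrow\quad\D_tv(Y)<0.
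\end{equation}

For $\tau>0$ put $D_\tau(x,t)=v(x,t+\tau)-v(x,t)$. Writing $a=v(x,t)$ and $b=v(x,t+\tau)$, we have
\begin{equation}\label{difference}
\D_tD_\tau=\Lap D_\tau+(1-a^2-ab-b^2)D_\tau.
\end{equation}
Call $(x,t,\tau)$ a \emph{violation} if $a<b$ and $[a,b]$ meets $[-\frac34,\frac34]$.

\smallskip
\emph{Step 1. If there is no violation with shift $\tau$, then $D_\tau\leq0$.} On $\{D_\tau>0\}$, the values $a$ and $b$ are then both above $\frac34$ or both below $-\frac34$. So the coefficient in \eqref{difference} is at most $-\frac{11}{16}$ there. The positive part of $D_\tau$ is thus a bounded ancient subsolution of $\D_t-\Lap+\frac{11}{16}$, and it vanishes.

\smallskip
\emph{Step 2. For every violation, the segment $\{x\}\times[t,t+\tau]$ contains a point $Y$ with $\Theta(Y,\rho_0)\geq6/5$.} Choose $c\in[a,b]\cap[-\frac34,\frac34]$. If $c>a$, let $Y$ be the first point of the segment where $v=c$. If $c=a$, let it be the last such point. In both cases $\D_tv(Y)\geq0$, so $\rho(Y)\leq\rho_0$ by \eqref{flatpart}.

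\smallskip
\emph{Step 3. The shifts of the violations are bounded.} Suppose that there are violations with $\tau_j\to\infty$, and let $Y_j$ be as in Step 2. By Proposition \ref{models}(i), the rescalings $v^{Y_j,\sqrt{\tau_j}}$ subconverge to a model. Its density at the origin is at least $6/5$, so the origin is a point of extinction of a flow $\D K_t$. Hence $0$ is an interior point of $K_t$ for $t<0$, and $K_t$ is empty for $t>0$.

We may assume that the endpoints of the rescaled segments converge to $(0,-s)$ and $(0,1-s)$, where $s\in[0,1]$. If $s>0$, then $a_j\to1$ by (C), which contradicts $a_j\leq\frac34$. If $s<1$, then $b_j\to-1$, which contradicts $b_j\geq-\frac34$.

\smallskip
\emph{Step 4. Sliding.} By Steps 1 and 3, the number
\[
\tau_*=\inf\{\sigma>0: D_\tau\leq0\text{ for all }\tau\geq\sigma\}
\]
is finite. Suppose that $\tau_*>0$. By continuity $D_{\tau_*}\leq0$. By Step 1, there are violations $(x_j,t_j,\tau_j)$ with $\tau_j\to\tau_*$. Let $w$ be a smooth limit of $v(x_j+\cdot\,,t_j+\cdot)$. Then $w(x,t+\tau_*)\leq w(x,t)$ everywhere, with equality at the origin. The strong maximum principle, applied to \eqref{difference} for $w$, shows that
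\begin{equation}\label{periodic}
w(x,t+\tau_*)=w(x,t)\qquad\text{for all }x\text{ and all }t\leq0.
\end{equation}

On the other hand, Step 2 gives a point $Y$ with $\Theta_w(Y,\rho_0)\geq6/5$. By Proposition \ref{models}(ii), $w$ blows down to a positive cylinder along some sequence $R\to\infty$. Choose $x$ outside this cylinder at time $-1$ and inside it at time $-4$. By (C), $w(Rx,-R^2)\to-1$, while $w(Rx,t)\to1$ uniformly for $|t+4R^2|\leq\tau_*$. This contradicts \eqref{periodic}.

Thus $\tau_*=0$, which means that $\D_tv\leq0$. If $\D_tv$ vanished at a point, the strong maximum principle would make $v$ static at all earlier times. This is again incompatible with a cylindrical blowdown.
\end{proof}

\subsection*{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
We normalize so that $X=0$ and $r=1$. Let $u_j$ be any cylindrical sequence with $|u_j(0)|\leq\beta$. We show that the following assertions hold along a subsequence. First, $\D_tu_j(0)<0$. Second, if $u_j(0)=0$ and $\nabla u_j(0)\neq0$, then $V\to\infty$ and $V\min\{\rin,\rout\}$ is bounded away from zero. Third, if also $\eps_jV\to0$, then \eqref{slowest} holds. The existence of $\al$ and $\eta$ then follows by contradiction.

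If $\eps_j/\rho_j\to0$, all three assertions are contained in Proposition \ref{slow}. Otherwise we may assume that $\rho_j/\eps_j$ converges to some $\ell\in(0,\infty)$. Then $v_j=u_j^{0,\eps_j}$ subconverges smoothly to an ancient admissible solution $v$ with $\Theta_v(0,\ell)=6/5$. By Proposition \ref{models}(ii) and Theorem \ref{ancient}, we have $\D_tv(0)<0$. So there is a $c>0$ such that $\D_tv_j(0)\leq-c$ for large $j$. This proves the first assertion.

Now let $u_j(0)=0$ and $p_j=\nabla v_j(0)\neq0$. Modica's inequality gives $|p_j|\leq1$, so
\[
\eps_jV\geq c/|p_j|\geq c.
\]
Hence $V\to\infty$, and the third assertion is vacuous. Let $C_0$ be a universal bound for $|\nabla^2v_j(\cdot,0)|$. Then
\[
|v_j(y,0)-p_j\cdot y|\leq\tfrac12C_0|y|^2.
\]
It follows that $v_j(\cdot,0)$ is positive in the open ball of radius $|p_j|/C_0$ centered at $p_j/C_0$, and negative in the opposite ball. Therefore $V\min\{\rin,\rout\}\geq c/C_0$, which completes the proof.
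\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
Let $\{\mu_t\}$ be a limit of the energy measures. Its support lies in the level set flow, and its phase is $+1$ inside and $-1$ outside \cite{ESS92,Ilm93}. The singular set is $\HH^n$-negligible in almost every time slice. Since $|\nabla\chi_t|\leq2\mu_t$, we obtain $\mu_t=\theta\,\HH^n\res M_t$ for almost every $t$, with an integer valued function $\theta\geq1$.

We claim that $\theta=1$. Suppose that this is known for almost every time before some $T\geq0$. If $T>0$, then the Gaussian densities of $\{\mu_t\}$ at time $T$ are those of $M_t$, so they are less than $2$. By monotonicity and compactness, there is a $\sigma>0$ such that all Gaussian ratios at sufficiently small scales, centered at times in $(T,T+\sigma)$, are less than $2$. For $T=0$ the same follows from $\mu_0=\HH^n\res M_0$. Thus $\theta<2$ for almost every time in $(T,T+\sigma)$, and the claim follows.

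So the whole family $u_\eps$ converges to the flow $M_t$ with multiplicity one. The first part of the corollary now follows from (R) and from the definition of a tangent flow.

Suppose that $M_0\subset B_R$ is strictly mean convex. Comparison with the profiles $g((R-x\cdot e)/\eps)$ confines the nodal sets to $\overline{B_R}$. Shortly after the extinction time of $M_t$ we have $u_\eps\leq-\frac12$ everywhere, and this persists. Hence the nodal sets lie in a fixed compact subset of spacetime. Cover the singular set by finitely many neighborhoods in which Theorem \ref{main} applies to $u_\eps$. On the rest of $\{t\geq t_0\}$, the nodal sets converge in $C^2$ to a compact piece of a smooth embedded flow with $H>0$. There $\D_tu_\eps<0$, the speed is bounded above and away from zero, and the radii are bounded away from zero. This gives the stated estimates.

Finally, on compact sets inside $M_0$ and for small $\eps$, the nodal set is the graph $t=T_\eps(x)$ of a smooth function with $|\nabla T_\eps|=|\nabla u_\eps|/|\D_tu_\eps|$. These functions converge locally uniformly to the arrival time $T$ of $M_t$. Away from the singular set, their gradients converge by (R). Near the singular set, $|\nabla T_\eps|\leq\delta$ by Theorem \ref{main}(b), where $\delta>0$ is arbitrary. Hence $T_\eps\to T$ in $C^1_{\mathrm{loc}}$.
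\end{proof}

\end{document}
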